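\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Open Problem}

\newcommand{\Ohat}{\hat{O}}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Undirected Depth-First Search in Almost-Linear Work\\ and Subpolynomial Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that builds a depth-first search (DFS) tree of a connected undirected graph with $n$ vertices and $m$ edges in $m^{1+o(1)}$ work and $m^{o(1)}$ depth. Both bounds are optimal up to subpolynomial factors.

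To our knowledge, the smallest depth previously reached with almost-linear work was $\Otil(\sqrt n)$ \cite{GGQ23}. Polylogarithmic depth has been known since the 1980s, but through exact matching and with large polynomial work \cite{AA88}.

Our algorithm is a deterministic reduction, with polylogarithmic overhead, from DFS to $(1+\epsilon)$-approximate mincost flow with vertex capacities and costs. That problem was recently parallelized by means of length-constrained flow shortcuts \cite{HJLSW25}. The main technical contribution is the \emph{almost-blocking linkage}, a family of vertex-disjoint paths that can replace the exactly optimal family in the classical DFS algorithm and can be computed from approximate flows alone.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{Depth-first search} is among the first graph algorithms one learns, and many linear-time algorithms are built on it \cite{Tar72}. Its output in a connected undirected graph $G$ is a \emph{DFS tree}: a spanning tree, rooted at a given vertex, such that every edge of $G$ joins a vertex to one of its ancestors. The textbook algorithm advances one vertex at a time, and computing the particular tree it finds is P-complete \cite{Rei85}. Parallel algorithms therefore aim for an arbitrary DFS tree.

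Efficient parallel algorithms are classical for planar graphs \cite{Smi86,Hag90}. For general graphs, there have been two lines of work.\footnote{We write $\Otil(\cdot)$ to suppress $\polylog(n)$ factors and $\Ohat(\cdot)$ to suppress $n^{o(1)}$ factors.}
\begin{enumerate}
\item \emph{Low depth.} Aggarwal and Anderson \cite{AA88} placed DFS in RNC by reducing it to minimum-weight perfect matching. The work is a large polynomial, even on sparse graphs.
\item \emph{Low work.} Goldberg, Plotkin and Vaidya \cite{GPV93} avoided exact matching and obtained $\Otil(\sqrt n)$ depth with $\Otil(m\sqrt n)$ work. Three decades later, Ghaffari, Grunau and Qu \cite{GGQ23} lowered the work to $\Otil(m)$ at the same depth.
\end{enumerate}

Both lines repeatedly connect two sets of paths by many vertex-disjoint paths. The first chooses these connections optimally, which is an exact flow problem. The recent exact flow algorithm of \cite{BGJV25} has low work on dense graphs but again has depth $\Otil(\sqrt n)$. The second grows the connections edge by edge, and its depth comes from balancing their number against their length. Neither approach has resolved the following question.

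\begin{center}
\emph{Can a DFS tree of an undirected graph be computed\\ with almost-linear work and subpolynomial depth?}
\end{center}

\subsection{Our Results}

We show that it can.

\begin{theorem}\label{thm:main}
There is a randomized parallel algorithm that, given a connected undirected graph $G$ and a vertex $r$, computes a DFS tree of $G$ rooted at $r$ with high probability, in $\Ohat(m)$ work and $\Ohat(1)$ depth.
\end{theorem}

A root-to-leaf path of a DFS tree cannot be extended at its last vertex. Hence the same bounds hold for the \emph{maximal path} problem of Anderson \cite{And87}.

The randomness and the subpolynomial factors in Theorem~\ref{thm:main} come from a single subroutine, the approximate mincost flow algorithm of Haeupler, Jiang, Long, Saranurak and Wang \cite{HJLSW25} (Theorem~\ref{thm:flow} below). Any improvement to that subroutine carries over to DFS.

\begin{theorem}\label{thm:reduction}
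Suppose that $(1+\epsilon)$-approximate $s$-$t$ mincost flow, in undirected graphs with vertex capacities and costs, $N$ vertices and $M$ edges, can be solved for $\epsilon=\Theta(1/\log^5N)$ in work $M\cdot w(M)$ and depth $d(M)$, where $w$ and $d$ are nondecreasing. Then a DFS tree can be computed in work $\Otil(m\cdot w(M))$ and depth $\Otil(d(M))$ for some $M=O(m\log^2n)$. The reduction is deterministic.
\end{theorem}

\paragraph{Barriers for Ordered or Directed DFS.}
Two natural strengthenings of Theorem~\ref{thm:main} meet known obstacles. Prescribing the order in which neighbors are tried makes the problem P-complete \cite{Rei85}. In a directed graph, a DFS tree reveals all vertices reachable from the root, and we know of no reachability algorithm with almost-linear work and subpolynomial depth.

\subsection{Our Techniques}

\paragraph{Routing through Flow Shortcuts.}
The key idea of \cite{HJLSW25} is to add shortcuts after which every flow can be rerouted along paths with $\Ohat(1)$ edges. The rerouting loses a factor $1+\epsilon$ in length and a factor $\Ohat(1)$ in congestion, and the loss in congestion is removed afterwards. The depth of routing then no longer depends on how long the paths are, which was the bottleneck in \cite{GPV93,GGQ23}. Unlike earlier low-depth flow algorithms such as \cite{AKL24}, the method supports \emph{vertex} capacities, as disjoint paths require.

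We use the resulting flow theorem as a black box. Our reduction relies on its vertex capacities, its vertex costs and its $1+\epsilon$ precision. It also resembles \cite{HJLSW25} in first allowing congestion and then removing it.

\paragraph{Almost-Blocking Linkages.}
An approximate flow cannot simply be substituted into \cite{AA88}, whose analysis needs a consequence of exact optimality: a certain set of discarded vertices is completely cut off from the unused targets. We compute a linkage for which this holds after setting aside a $1/\Theta(\log n)$ fraction of the paths (Theorem~\ref{thm:linkage}). The method is a simultaneous binary search, one on each path, in a graph whose capacities have been raised to $\Theta(\log^2n)$. This is the new part of the paper.

\paragraph{Earlier Ideas that We Use.}
The framework of Sections~\ref{sec:separator} and~\ref{sec:dfs} is due to Aggarwal and Anderson \cite{AA88}; see also \cite{AAK90}. It consists of path separators, long and short paths, and an argument that one of two vertex sets can be dropped. We reprove it in a form that tolerates errors. Our binary search can be viewed as a parallel approximation of the ``simultaneous eating'' rule of Bogomolnaia and Moulin \cite{BM01}. Halving flows along Euler partitions is a standard device \cite{Gab76,Coh95}.

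\subsection{Organization}

Section~\ref{sec:overview} explains the algorithm informally, and Section~\ref{sec:prelim} collects definitions and cited results. Section~\ref{sec:routing} turns approximate flows into four routing subroutines. Section~\ref{sec:linkage} combines them into almost-blocking linkages. Section~\ref{sec:separator} constructs a path separator, and Section~\ref{sec:dfs} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:reduction}.

\section{Overview}\label{sec:overview}

A DFS tree can be built recursively from one path that starts at the root and whose removal leaves components of at most $n/2$ vertices. To find such a path, one starts with $n$ single-vertex paths and repeatedly merges paths, while making sure that their union still separates the graph in this sense.

\subsection{Merging Paths, and the Role of Exactness}

Call $k$ of the current paths \emph{long} and the others \emph{short}. A \emph{linkage} connects some long paths to distinct short paths by disjoint routes. A linked long path leaves along its route and absorbs at least half of the short path it reaches. Its portion between the loose end and the start of the route is discarded. An unlinked long path is discarded entirely.

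Discarding vertices may create a large component. Aggarwal and Anderson choose a maximum linkage that discards as few vertices as possible. Then there is no \emph{escape}, that is, no further disjoint route from a discarded vertex to an unlinked short path. It follows that the discarded vertices or the unlinked short paths can be safely dropped, and either outcome is progress.

A few escapes are harmless, since we can keep the paths involved in the separator. However, approximating the number of discarded vertices within $1+\epsilon$ does not make escapes few. Every route might start just one vertex too late, and each of the $k$ skipped vertices might have its own escape.

\subsection{Binary Search with Congestion}

Each long path wants to find its earliest vertex from which a route is still available. It could probe an interval of its vertices, move on if no route is available, and otherwise recurse into the first half. The difficulty is that all paths search at once. One path may fail only because another path's probe occupies a bottleneck. That failure remains meaningful only if the probe is kept, and a long path can keep just one route.

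We therefore give every vertex capacity $K\gg\log n$ and let each long path keep $K$ successful probes. A failed interval is declared \emph{dead}, and the dead intervals form a prefix of the path. Two observations make the search work.
\begin{itemize}
\item Each success creates at most two new intervals, so every search ends within $2K$ rounds.
\item At the end, a successful probe can extend beyond the first live vertex only if it is an ancestor of that vertex in the search tree. At most $O(\log n)$ of the $K$ probes do so.
\end{itemize}
Thus nearly all routes start at vertices that are preceded only by dead vertices.

\subsection{Removing the Congestion}

We split the routing of congestion $K$ into $K$ linkages. Splitting rewires the routes, so it would not suffice for the dead vertices to be blocked by one particular set of routes. We instead let a probe succeed only if it increases the \emph{maximum} flow of all successful probes. The dead vertices then lie behind a cut that every routing of these probes nearly saturates. On average over the $K$ linkages, few vertices of this cut are unused, and so some linkage has few escapes.

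Measuring small increases of a maximum flow is where we need precision $1+\epsilon$. Vertex costs let us give earlier probes priority over new ones.

\section{Preliminaries}\label{sec:prelim}

The input $G=(V,E)$ is connected and undirected, with $n$ vertices and $m$ edges. For a path or a family of paths $P$, we write $V(P)$ for its vertex set. We work in the PRAM model. Sorting, list ranking, connected components, spanning forests, and extracting a path from a tree all take $\Otil(m)$ work and $\Otil(1)$ depth deterministically \cite{Jaj92}.

\paragraph{Parameters.}
Set
\[
\lambda=1+\lfloor\log_2n\rfloor,\qquad \delta=\frac1{100\lambda},\qquad
K=2^{\lceil\log_2(3\lambda/\delta)\rceil},\qquad
\epsilon=\frac{\delta}{54K^2},\qquad k_0=\frac{54K}{\delta}.
\]
Thus $K=\Theta(\log^2n)$, $\epsilon=\Theta(1/\log^5n)$ and $k_0=\Theta(\log^3n)$. In a recursive call, $n$ denotes the number of vertices of the current graph.

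\subsection{Flows}

We rely on two published results. The cost of a flow is the sum, over all vertices and edges, of their cost times the amount of flow passing through them.

\begin{theorem}[{\cite[Theorems 1.1 and 7.3]{HJLSW25}}]\label{thm:flow}
Consider an undirected graph with $N$ vertices and $M$ edges, whose vertices and edges have nonnegative, polynomially bounded integer capacities and costs. Given vertices $s,t$, a budget $B$ and a precision $1/\polylog(N)<\epsilon<1$, a randomized algorithm computes, with high probability, a capacity-respecting $s$-$t$ flow of cost at most $B$ whose value is within a factor $1+\epsilon$ of the largest such value. It outputs the amount of flow on each edge in each direction. The work is $M^{1+o(1)}$ and the depth is $M^{o(1)}$.
\end{theorem}

\begin{lemma}[\cite{Coh95}, as stated in {\cite[Section 7.1]{HJLSW25}}]\label{lem:round}
Given a fractional single-commodity flow $f$ in a directed graph with $M$ arcs and arc costs, one can compute an integral flow $\hat f$ with $\lfloor f(a)\rfloor\le\hat f(a)\le\lceil f(a)\rceil$ on every arc $a$, whose cost exceeds that of $f$ by an inverse polynomial amount at most. The algorithm is deterministic and takes $\Otil(M)$ work and $\Otil(1)$ depth.
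\end{lemma}

We call a procedure \emph{efficient} if it is deterministic and uses $\Otil(m)$ work and $\Otil(1)$ depth, apart from $\Otil(1)$ calls to an algorithm for the flow problem of Theorem~\ref{thm:flow}. These calls must have precision $\epsilon$ and be on graphs with $O(Km)$ edges and between $n$ and $O(Kn)$ vertices. Until Section~\ref{sec:dfs}, we assume that all calls succeed.

\subsection{Tokens and Routings}

A \emph{routing instance} in $G$ consists of:
\begin{itemize}
\item a set $W$ of \emph{free} vertices;
\item a family of disjoint subsets of $V\setminus W$, called \emph{sinks};
\item a finite set of \emph{tokens}. Each token is a nonempty vertex set disjoint from $W$ and from the sinks. Distinct tokens may overlap or consist of the same vertices.
\end{itemize}
A \emph{route} is a walk $(x,w_1,\dots,w_j,y)$ with $j\ge0$, where $x$ lies in a token, all $w_i$ are free, and $y$ lies in a sink. We call $x$ its \emph{start} and $(w_1,\dots,w_j)$ its \emph{interior}. The route \emph{meets} its interior vertices and the sink containing $y$.

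A \emph{$c$-routing} $F$ assigns to some of the tokens one route each, starting in that token. Every free vertex may be visited at most $c$ times in total, and at most $c$ routes may end in each sink. The number of routes is denoted by $|F|$. In a $1$-routing, the interiors are vertex-disjoint simple paths, possibly empty.

For a set $\cA$ of tokens, let $\rho(\cA)$ be the maximum size of a $K$-routing that uses only tokens of $\cA$.

\begin{fact}\label{fact:rank}
\begin{enumerate}
\item[(a)] The function $\rho$ is the rank function of a matroid on the tokens. In particular, it is monotone and submodular, and adding one token increases it by at most one.
\item[(b)] For every $\cA$, there are a set $X$ of free vertices and sinks and a set $Y\subseteq\cA$ such that $K|X|+|Y|=\rho(\cA)$ and every route starting in a token of $\cA\setminus Y$ meets $X$.
\end{enumerate}
\end{fact}

\begin{proof}
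Form a directed network with a node of capacity one for each token, an uncapacitated node for each vertex lying in a token, and a node of capacity $K$ for each free vertex and each sink. The source points to the tokens, and each token points to its vertices. These vertices and the free vertices point to the adjacent free vertices and sinks. Each sink points to the target. Up to cycles, integral flows are exactly the $K$-routings. Part (b) is the max-flow min-cut theorem. After replacing nodes by copies according to their capacities, part (a) is the theorem that linkable sets form a matroid \cite{Per68}.
\end{proof}

\section{Routings from Approximate Flows}\label{sec:routing}

Throughout this section, every vertex lies in at most $K$ tokens.

\subsection{Approximately Maximum and Maximal Routings}

\begin{lemma}\label{lem:approx}
Let $c\in\{1,K\}$, let some tokens be marked, and let $B\ge0$ be an integer. Let $\mu$ be the maximum size of a $c$-routing that uses at most $B$ marked tokens. An efficient procedure finds such a routing of size at least $(1-\epsilon)\mu-1$.
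\end{lemma}

\begin{proof}
If $B=0$, delete the marked tokens and replace $B$ by $1$.

\medskip\noindent\textbf{The Network.}
Build an undirected graph from $G[W]$ by adding a node for every token, a node for every sink, and two nodes $s,t$. Join $s$ to all token nodes and $t$ to all sink nodes. Join each token node to the free vertices and sinks adjacent to that token in $G$. Join each sink node to the adjacent free vertices.

Token nodes have capacity one, while free vertices and sink nodes have capacity $c$. All other capacities are large. Marked token nodes have cost one, and all other costs are zero. Keep only the component of $s$, returning the empty routing if it misses $t$. Pad it to at least $n$ vertices with leaves attached to $s$. The graph has $O(Km)$ edges and $O(Kn)$ vertices.

A $c$-routing with at most $B$ marked tokens gives a flow of the same value and cost at most $B$. So one flow call returns value at least $(1-\epsilon)\mu$.

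\medskip\noindent\textbf{Rounding.}
Replace each node by an arc from an in-copy to an out-copy, which carries the capacity and the cost of the node. Add an arc into $s$ from a new source, carrying the flow value. Apply Lemma~\ref{lem:round}. The integral flow respects the capacities and has value at least $(1-\epsilon)\mu-1$. Its cost is an integer less than $B+1$, hence at most $B$.

\medskip\noindent\textbf{Extracting Routes.}
Pair incoming with outgoing units at every node and apply list ranking. This decomposes the flow into $s$-$t$ walks and closed walks, of total length $O(Kn)$. Drop the closed walks.

In each $s$-$t$ walk, consider the part between the last visit to $s$ and the next visit to $t$. It begins with a token node and ends with a sink node. Take its first sink node and the last token node before it. Only free vertices lie between the two, so we obtain a route for that token. These routes form a $c$-routing by the capacity constraints. Each marked token used contributes one unit to the cost.
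\end{proof}

A $1$-routing is \emph{maximal} if no route can be added to it.

\begin{lemma}\label{lem:maximal}
An efficient procedure finds a maximal $1$-routing.
\end{lemma}

\begin{proof}
Let $\mu$ be the maximum size of a $1$-routing. Apply Lemma~\ref{lem:approx} without marked tokens. If the result is empty but a route exists, find one using a spanning forest of $G[W]$. For $\mu\ge1$, this gives at least $\max\{1,\mu/2-1\}\ge\mu/4$ routes.

Keep these routes, delete their tokens, interiors and sinks, and repeat. Any $1$-routing of the remaining instance can be added to the routes just found, so the new maximum is at most $3\mu/4$. After $O(\log n)$ iterations, no route remains.
\end{proof}

\subsection{Extending a Set of Tokens}

The next subroutine decides which new tokens to accept, giving priority to the old ones.

\begin{lemma}\label{lem:extend}
Let $\cT$ and $\cR$ be disjoint sets of tokens, and let $\eta\ge\epsilon|\cT\cup\cR|+1$. An efficient procedure finds $\cR'\subseteq\cR$ such that
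\begin{align}
\rho(\cT\cup\cR')&\ge\rho(\cT)+|\cR'|-3\eta,\label{eq:independent}\\
\rho(\cT\cup\cR)&\le\rho(\cT)+|\cR'|+2\eta.\label{eq:spanning}
\end{align}
\end{lemma}

\begin{proof}
Write $g=\rho(\cT\cup\cR)-\rho(\cT)$. Each use of Lemma~\ref{lem:approx} below has $c=K$ and additive error at most $\eta$.

Two calls give integers $a_0\in[\rho(\cT)-\eta,\rho(\cT)]$ and $a_1\in[\rho(\cT\cup\cR)-\eta,\rho(\cT\cup\cR)]$. Set $B=\max\{0,a_1-a_0\}$, so that $|B-g|\le\eta$. Make a third call on $\cT\cup\cR$, with the tokens of $\cR$ marked and budget $B$. Let $\cR'$ be the set of marked tokens that it uses.

By Fact~\ref{fact:rank}(a), a basis of $\cT$ can be extended by $\min\{B,g\}\ge g-\eta$ tokens of $\cR$. Hence the third call returns at least $\rho(\cT)+g-2\eta$ routes, and
\[
\rho(\cT)+g-2\eta\ \le\ \rho(\cT\cup\cR')\ \le\ \rho(\cT)+|\cR'|.
\]
Comparing the two ends gives \eqref{eq:spanning}. The first inequality, together with $|\cR'|\le B\le g+\eta$, gives \eqref{eq:independent}.
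\end{proof}

\subsection{Splitting a Routing into Linkages}

Let $L$ be a family of vertex-disjoint paths that avoid the free vertices and the sinks. A \emph{linkage} for $L$ is a $1$-routing whose tokens are the sets $V(\ell)$ for $\ell\in L$.

\begin{lemma}\label{lem:split}
Let $F$ be a $K$-routing whose routes all start in $V(L)$, with at most $K$ starting on each $\ell\in L$. An efficient procedure finds linkages $P_1,\dots,P_K$ such that, for every vertex $x$, the total number of their routes that start at $x$ equals the number of routes of $F$ that start at $x$.
\end{lemma}

\begin{proof}
Use the directed network from the proof of Fact~\ref{fact:rank}, with one token $V(\ell)$ for each $\ell\in L$. Replace each token node, free vertex and sink node by an arc, which we call \emph{special}. Add a return arc from the target to the source. The routing $F$ defines an integral circulation $f$ with at most $K$ units on every special arc.

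The arcs with odd flow form an undirected multigraph in which all degrees are even. Pair them at each node to obtain closed trails, and orient each trail by list ranking. Set $\sigma(a)=+1$ if an odd arc $a$ agrees with the orientation, $\sigma(a)=-1$ if it disagrees, and $\sigma(a)=0$ on even arcs. Then $\sigma$ is a circulation. The two circulations $(f\pm\sigma)/2$ are nonnegative and integral, sum to $f$, and carry at most $\lceil f(a)/2\rceil$ on each arc $a$.

Repeat this on both halves for $\log_2K$ levels. We obtain $K$ circulations that sum to $f$ and carry at most one unit on each special arc. Without the return arc, each decomposes into internally disjoint source-target paths and cycles. Such a cycle contains only free vertices, because token nodes are entered only from the source, vertices of $L$ only from token nodes, and sinks lead only to the target. Dropping the cycles therefore leaves a linkage and preserves the flow through every vertex of $L$.
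\end{proof}

\section{Almost-Blocking Linkages}\label{sec:linkage}

Fix free vertices, sinks and a family $L$ of paths as in Lemma~\ref{lem:split}. Number the vertices of each path consecutively, starting from either end.

\begin{definition}\label{def:escape}
Let $P$ be a linkage for $L$. If the route of $\ell\in L$ starts at its $i$-th vertex, the \emph{discarded part} $D_\ell$ consists of its first $i-1$ vertices. If $\ell$ has no route, then $D_\ell=V(\ell)$.

An \emph{escape routing} for $P$ is a $1$-routing whose tokens are the nonempty sets $D_\ell$, and which avoids all free vertices and sinks met by $P$.
\end{definition}

The main result of this section is a linkage whose escapes can be blocked by a few more routes.

\begin{theorem}\label{thm:linkage}
If $k=|L|\ge k_0$, an efficient procedure finds a linkage $P$ and a maximal escape routing $Z$ for $P$ with $|Z|\le\delta k$.
\end{theorem}

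\subsection{The Algorithm}

Set $\eta=\epsilon Kk+1$. Each path $\ell$ keeps a stack of intervals of its vertices, which initially holds the single interval $V(\ell)$. We also keep a set $\cT$ of \emph{accepted} tokens and a set $\cN$ of \emph{rejected} tokens, both initially empty. A path is \emph{active} if its stack is nonempty and it has fewer than $K$ accepted tokens.

\paragraph{Step 1 (search).}
While some path is active, perform the following round. Every active path creates a new token equal to the top interval $J$ of its stack. Let $\cR$ be the set of these tokens. Apply Lemma~\ref{lem:extend} to $\cT$ and $\cR$, obtaining $\cR'$. Then every active path updates its state.
\begin{itemize}
\item If its token is in $\cR'$, the token joins $\cT$. If $|J|\ge2$, replace $J$ on the stack by its two halves, of sizes $\lceil|J|/2\rceil$ and $\lfloor|J|/2\rfloor$, with the earlier half on top. If $|J|=1$, leave the stack unchanged.
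\item Otherwise, the token joins $\cN$. Pop $J$ and declare its vertices \emph{dead}.
\end{itemize}
Each path has at most $K$ tokens in $\cT\cup\cR$, so the hypotheses of Lemma~\ref{lem:extend} hold.

\paragraph{Step 2 (route and split).}
Use Lemma~\ref{lem:approx} to compute a $K$-routing $F$ for the tokens $\cT$, with none marked. Split it into linkages $P_1,\dots,P_K$ by Lemma~\ref{lem:split}.

\paragraph{Step 3 (block the escapes).}
For each $j$, compute a maximal escape routing $Z_j$ for $P_j$ by Lemma~\ref{lem:maximal}. Return a pair $(P_j,Z_j)$ that minimizes $|Z_j|$.

\subsection{Proof of Correctness: The Search}

At all times, the dead vertices of a path form a prefix. Its stack, read from the top, partitions the remaining vertices in order. If the stack is nonempty, we call the first vertex that is not dead the \emph{head}.

\begin{claim}\label{clm:rounds}
Step 1 has fewer than $2K$ rounds.
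\end{claim}

\begin{proof}
Suppose an active path has $a$ accepted and $b$ rejected tokens. Its stack has at most $1+a-b$ intervals and is nonempty, so $b\le a\le K-1$. It has therefore taken part in at most $2K-2$ rounds so far. A path that becomes inactive stays inactive.
\end{proof}

From now on, $\cT$, $\cN$, the dead vertices and the heads refer to the end of Step 1.

\begin{claim}\label{clm:late}
If $\ell$ has a head, then at most $\lambda$ of its accepted tokens contain a vertex after the head.
\end{claim}

\begin{proof}
Every token begins at the vertex that was the head when it was created, and the head only moves forward. Hence a token in question contains the final head and has at least two vertices.

All intervals of $\ell$ are nodes of one binary tree, obtained by repeated halving. At most $\lceil\log_2n\rceil\le\lambda$ of its internal nodes contain a given vertex. Each internal node is accepted at most once, because it is then replaced by its halves.
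\end{proof}

The next claim says that the accepted tokens can almost all be routed, and that adding the rejected tokens hardly increases the maximum flow.

\begin{claim}\label{clm:ranks}
We have $|F|\ge|\cT|-7K\eta$ and $\rho(\cT\cup\cN)\le|\cT|+4K\eta$.
\end{claim}

\begin{proof}
Summing \eqref{eq:independent} over the rounds gives $\rho(\cT)\ge|\cT|-6K\eta$. Step 2 loses at most another $\eta$, which proves the first bound.

For the second, let $\cR_i$ and $\cR_i'$ be the sets of round $i$. Let $\cT_i$ be the tokens accepted in the first $i$ rounds, and let $\cA_i\supseteq\cT_i$ be all tokens created in those rounds. By submodularity and \eqref{eq:spanning},
\[
\rho(\cA_i)-\rho(\cA_{i-1})\ \le\ \rho(\cT_{i-1}\cup\cR_i)-\rho(\cT_{i-1})\ \le\ |\cR_i'|+2\eta.
\]
Sum this over the fewer than $2K$ rounds.
\end{proof}

\subsection{Proof of Correctness: Counting Escapes}

Call $\ell$ \emph{good for $P_j$} if its discarded part under $P_j$ contains only dead vertices, and \emph{bad} otherwise. Let $b_j$ be the number of paths that are bad for $P_j$.

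\begin{claim}\label{clm:bad}
$\sum_{j=1}^Kb_j\le\lambda k+7K\eta$.
\end{claim}

\begin{proof}
A path with an empty stack is entirely dead, so it is always good. Any other path $\ell$ has exactly $K$ accepted tokens. Suppose $F$ leaves $u_\ell$ of them unrouted. By Lemma~\ref{lem:split}, $\ell$ has a route in exactly $K-u_\ell$ of the linkages. By that lemma and Claim~\ref{clm:late}, at most $\lambda$ of these routes start after the head.

Whenever the route starts at or before the head, $\ell$ is good. So $\ell$ is bad for at most $u_\ell+\lambda$ linkages. Finally, $\sum_\ell u_\ell\le|\cT|-|F|\le7K\eta$.
\end{proof}

\paragraph{A Cut Behind Which the Dead Vertices Lie.}
Apply Fact~\ref{fact:rank}(b) to $\cT\cup\cN$ to obtain $X$ and $Y$. These sets are used only in the analysis. Let $U$ be the set of vertices $x\in V(L)$ such that every route starting at $x$ meets $X$. Every token of $(\cT\cup\cN)\setminus Y$ is contained in $U$.

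Let $p_j$ be the number of routes of $P_j$ that start in $U$. These routes meet distinct elements of $X$, so $p_j\le|X|$.

\begin{claim}\label{clm:cut}
$\sum_{j=1}^K(|X|-p_j)+|Y\cap\cN|\le11K\eta$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:split}, $\sum_jp_j$ is the number of routes of $F$ that start in $U$. This includes the route of every routed token outside $Y$. Claim~\ref{clm:ranks} now gives
\begin{align*}
\sum_jp_j&\ \ge\ |\cT|-7K\eta-|Y\cap\cT|,\\
K|X|+|Y\cap\cT|+|Y\cap\cN|&\ \le\ |\cT|+4K\eta.
\end{align*}
Subtract the first inequality from the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linkage}]
Fix $j$. Each route of $Z_j$ starts in the discarded part of a different path $\ell$. There are three cases.
\begin{enumerate}
\item The path $\ell$ is bad for $P_j$. There are at most $b_j$ such routes.
\item Some rejected token of $\ell$ lies in $Y$. There are at most $|Y\cap\cN|$ such routes.
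\item Neither holds. Then $D_\ell$ is covered by rejected tokens outside $Y$, so $D_\ell\subseteq U$ and the route meets $X$. The routes of $P_j$ and $Z_j$ together meet each element of $X$ at most once. Hence there are at most $|X|-p_j$ such routes.
\end{enumerate}
Averaging over $j$ and applying Claims~\ref{clm:bad} and~\ref{clm:cut}, we obtain
\begin{align*}
\min_j|Z_j|&\le\frac1K\sum_jb_j+|Y\cap\cN|+\frac1K\sum_j(|X|-p_j)\\
&\le\frac{\lambda k}{K}+7\eta+11K\eta\\
&\le\frac{\lambda k}{K}+18\epsilon K^2k+18K.
\end{align*}
Each of the last three terms is at most $\delta k/3$, because $K\ge3\lambda/\delta$, $\epsilon=\delta/(54K^2)$ and $k\ge54K/\delta$.

\medskip\noindent\textbf{Work and Depth.}
The algorithm uses Lemma~\ref{lem:extend} fewer than $2K$ times, Lemmas~\ref{lem:approx} and~\ref{lem:split} once more, and Lemma~\ref{lem:maximal} $K$ times. Since $K=\Otil(1)$, it is efficient.
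\end{proof}

\section{Path Separators}\label{sec:separator}

Call a component \emph{large} if it has more than $n/2$ vertices. A vertex set is a \emph{separator} if deleting it leaves no large component. A \emph{path separator} is a family of vertex-disjoint simple paths whose union is a separator.

\begin{theorem}\label{thm:separator}
Given a vertex $r$, an efficient procedure finds a simple path that starts at $r$ and whose vertex set is a separator.
\end{theorem}

We measure progress by a potential. For a path $p$, let $\psi(p)=1+\lfloor\log_2|V(p)|\rfloor\le\lambda$, and let the empty path have potential zero. To \emph{absorb} $p$ from one of its vertices $y$ means to walk from $y$ to the farther end of $p$ and to replace $p$ by the part that was not visited. That part has fewer than half of the vertices of $p$, so the potential drops by at least one.

\subsection{Reducing the Number of Paths}

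\begin{lemma}\label{lem:phase}
Given a path separator with $q\ge10k_0$ paths, an efficient procedure finds a path separator with at most $0.95q$ paths.
\end{lemma}

\paragraph{The Algorithm.}
Let $k=\lceil q/5\rceil$. We maintain a path separator $Q$, partitioned into \emph{long} paths $L$, \emph{short} paths $S$ and \emph{frozen} paths. These names are labels and do not refer to lengths. Initially, any $k$ paths are long and the others are short. At the start of each iteration, we will have $k_0\le k/2\le|L|\le k$.

An iteration applies Theorem~\ref{thm:linkage} to $L$, with free vertices $V\setminus V(Q)$ and with the vertex sets of the short paths as sinks. This gives $P$ and $Z$, where $|Z|\le\delta k$. Define three vertex sets:
\begin{itemize}
\item $Q^*$ is $V(Q)$ together with the interiors of all routes of $P$ and $Z$;
\item $A$ is the union of the discarded parts $D_\ell$ that $Z$ does not use as tokens;
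\item $B$ is the union of the short paths in which no route of $P$ or $Z$ ends.
\end{itemize}

\begin{claim}\label{clm:dichotomy}
At least one of $Q^*\setminus A$ and $Q^*\setminus B$ is a separator.
\end{claim}

\begin{proof}
Suppose $G-(Q^*\setminus A)$ has a large component $C_A$ and $G-(Q^*\setminus B)$ has a large component $C_B$. They share a vertex $v$. Since $A$ and $B$ are disjoint, $v\notin Q^*$.

Let $C$ be the component of $v$ in $G-Q^*$. It is not large, because $Q^*\supseteq V(Q)$. Hence $C$ is a proper subset of $C_A$ and must have a neighbor in $A$. In the same way, it has a neighbor in $B$. So there is a route from $A$ through $C$ to $B$. This route can be added to $Z$, contradicting maximality.
\end{proof}

We determine which case holds by computing connected components.

\medskip\noindent\underline{Case 1: $Q^*\setminus B$ is a separator.}
Stop, and return the long paths, the frozen paths, the nonempty interiors of the routes of $P$ and $Z$, and the short paths in which these routes end. They are disjoint, and their union is $Q^*\setminus B$.

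\medskip\noindent\underline{Case 2: otherwise, $Q^*\setminus A$ is a separator.}
Every route of $P$ yields a new long path. It follows its old long path $\ell$ from the last vertex back to the start of the route, continues along the route, and absorbs the short path where the route ends. These $|P|$ paths replace $L$.

For every route of $Z$, freeze its token $D_\ell$, which is a subpath of $\ell$, and freeze its interior if that is nonempty. The new family consists of disjoint simple paths with union $Q^*\setminus A$. If $|P|<k/2$, stop and return this family. Otherwise, begin another iteration.

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
The total potential of the short paths starts at no more than $q\lambda\le5k\lambda$. Every iteration other than the last lowers it by at least $|P|\ge k/2$. There are thus at most $10\lambda+1\le11\lambda$ iterations, and the procedure is efficient.

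Each iteration accounts for at most $2|Z|$ additional paths. In Case 2 these are the newly frozen paths, and in Case 1 they are the interiors and sinks of $Z$. Their total number is at most $11\lambda\cdot2\delta k=0.22k$.

If we stop in Case 1, the other returned paths are at most $k$ long paths, $k$ interiors of $P$ and $k$ short paths. The total is at most $3.22k\le0.95q$.

If we stop in Case 2, there are fewer than $k/2$ long paths. There are at most $q-k$ short paths, since their number never increases. The total is at most $q-0.28k\le0.95q$.
\end{proof}

\subsection{From Few Paths to One: Proof of Theorem~\ref{thm:separator}}

Start with the $n$ single-vertex paths. After $O(\log n)$ applications of Lemma~\ref{lem:phase}, we have a path separator with fewer than $10k_0$ paths. Delete $r$ from it, which splits at most one path, and call the resulting family $Q$. Let $R$ be the path consisting of $r$ alone. We maintain the following invariant.
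\begin{quote}
$R$ is a simple path starting at $r$ and is disjoint from the paths of $Q$. If $G-V(R)$ has a large component $C$, then $G[C]-V(Q)$ has no large component.
\end{quote}

\paragraph{The Algorithm.}
While $G-V(R)$ has a large component $C$, do the following.
\begin{enumerate}
\item Let $x$ be the last vertex of $R$ with a neighbor in $C$, which exists because $G$ is connected. Delete the part of $R$ after $x$.
\item By the invariant, $C$ contains a vertex of $Q$. Using a spanning tree of $G[C\cup\{x\}]$, find a path from $x$ through $C$ that stops at its first vertex $y\in V(Q)$.
\item Append this path to $R$, and then absorb the path of $Q$ that contains $y$.
\end{enumerate}

\paragraph{Correctness.}
The first step deletes no neighbor of $C$, so $C$ remains a component of $G-V(R)$. It is the only large one. The other two steps keep $R$ simple and disjoint from $Q$, and they only add vertices to $R$. Any new large component therefore lies inside $C$. Every vertex that leaves $Q$ joins $R$, so the invariant is preserved. When the loop ends, $V(R)$ is a separator.

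\paragraph{Work and Depth.}
Each iteration lowers the total potential of $Q$. There are thus $O(k_0\lambda)=O(\log^4n)$ iterations, each with $\Otil(m)$ work and $\Otil(1)$ depth. \qed

\section{Depth-First Search: Proof of the Main Theorems}\label{sec:dfs}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
If $G$ has one vertex, return it. Otherwise, compute a path $R$ from $r$ by Theorem~\ref{thm:separator}. For every component $C$ of $G-V(R)$, let $x_C$ be the last vertex of $R$ with a neighbor in $C$, and let $r_C\in C$ be such a neighbor. In parallel for all $C$, recursively compute a DFS tree of $G[C]$ rooted at $r_C$, and attach $r_C$ as a child of $x_C$.

\medskip\noindent\textbf{Correctness.}
The result is a spanning tree rooted at $r$. An edge with both ends on $R$ joins a vertex to an ancestor. So does an edge inside a component, by induction. An edge between $C$ and $R$ ends at $x_C$ or at an earlier vertex of $R$, and these are ancestors of all of $C$. No edge joins two different components.

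\medskip\noindent\textbf{Work and Depth.}
The number of vertices at least halves in each recursive call, so there are $O(\log n)$ levels. The graphs on one level are disjoint. A call on a graph with $n'$ vertices and $m'$ edges makes $\Otil(1)$ flow calls, each on $O(m'\log^2n')$ edges and with precision $\Theta(1/\log^5n')$. The number $N$ of vertices in each flow call satisfies $\log N=\Theta(\log n')$, so this precision is of the required order. Since $w$ and $d$ are nondecreasing, each level takes $\Otil(m\cdot w(M))$ work and $\Otil(d(M))$ depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:flow} in Theorem~\ref{thm:reduction}, taking $w$ and $d$ to be nondecreasing subpolynomial functions.

The success probability of a flow call depends on the size of its own instance, which may be much smaller than the input. We therefore run $O(\log n)$ independent copies of each call, where $n$ now refers to the original graph. We stop each copy at its stated work and depth bounds, check the capacities, cost and flow conservation of its output, and keep a feasible flow of largest value. Each call then fails with probability at most $n^{-c}$, for any desired constant $c$. A union bound over the polynomially many calls completes the proof.
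\end{proof}

\section{Conclusions and Open Problems}

We have shown that undirected DFS reduces to approximate vertex-capacitated mincost flow with polylogarithmic overhead, and hence admits almost-linear work and subpolynomial depth. Three questions remain.

\paragraph{Polylogarithmic Depth.}
Our depth is subpolynomial but not polylogarithmic. By Theorem~\ref{thm:reduction}, it would suffice to improve the flow subroutine. DFS may be easier than the general flow problem, since our networks have polylogarithmic vertex capacities and costs in $\{0,1\}$.

\begin{question}
Can an undirected DFS tree be computed in $\Otil(m)$ work and $\Otil(1)$ depth?
\end{question}

\paragraph{Deterministic Algorithms.}
The reduction uses no randomness. The flow algorithm uses it only to build neighborhood covers \cite[Remark 7.4]{HJLSW25}, so derandomizing those would make Theorem~\ref{thm:main} deterministic.

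\paragraph{Other Models.}
Apart from its flow calls, the reduction needs only connectivity computations and operations on paths of total size $\Otil(n)$. It may therefore be useful beyond the PRAM.

\begin{question}
Can almost-blocking linkages, and through them DFS trees, be computed in $n^{o(1)}$ passes over an edge stream with $n^{1+o(1)}$ space?
\end{question}

\begin{thebibliography}{HJLSW25}

\bibitem[AA88]{AA88}
A.~Aggarwal and R.~J. Anderson.
A random NC algorithm for depth first search.
\emph{Combinatorica}, 8(1), 1988.

\bibitem[AAK90]{AAK90}
A.~Aggarwal, R.~J. Anderson, and M.-Y. Kao.
Parallel depth-first search in general directed graphs.
\emph{SIAM Journal on Computing}, 19(2), 1990.

\bibitem[AKL+24]{AKL24}
A.~Agarwal, S.~Khanna, H.~Li, P.~Patil, C.~Wang, N.~White, and P.~Zhong.
Parallel approximate maximum flows in near-linear work and polylogarithmic depth.
In \emph{SODA}, 2024.

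\bibitem[And87]{And87}
R.~J. Anderson.
A parallel algorithm for the maximal path problem.
\emph{Combinatorica}, 7(4), 1987.

\bibitem[BGJV25]{BGJV25}
J.~van den Brand, H.~Gholizadeh, Y.~Jiang, and T.~de Vos.
Parallel minimum cost flow in near-linear work and square root depth for dense instances.
In \emph{SPAA}, 2025.

\bibitem[BM01]{BM01}
A.~Bogomolnaia and H.~Moulin.
A new solution to the random assignment problem.
\emph{Journal of Economic Theory}, 100(2), 2001.

\bibitem[Coh95]{Coh95}
E.~Cohen.
Approximate max-flow on small depth networks.
\emph{SIAM Journal on Computing}, 24(3), 1995.

\bibitem[Gab76]{Gab76}
H.~N. Gabow.
Using Euler partitions to edge color bipartite multigraphs.
\emph{International Journal of Computer and Information Sciences}, 5(4), 1976.

\bibitem[GGQ23]{GGQ23}
M.~Ghaffari, C.~Grunau, and J.~Qu.
Nearly work-efficient parallel DFS in undirected graphs.
In \emph{SPAA}, 2023.

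\bibitem[GPV93]{GPV93}
A.~V. Goldberg, S.~A. Plotkin, and P.~M. Vaidya.
Sublinear-time parallel algorithms for matching and related problems.
\emph{Journal of Algorithms}, 14(2), 1993.

\bibitem[Hag90]{Hag90}
T.~Hagerup.
Planar depth-first search in $O(\log n)$ parallel time.
\emph{SIAM Journal on Computing}, 19(4), 1990.

\bibitem[HJLSW25]{HJLSW25}
B.~Haeupler, Y.~Jiang, Y.~Long, T.~Saranurak, and S.~Wang.
Parallel $(1+\epsilon)$-approximate multi-commodity mincost flow in almost optimal depth and work.
arXiv:2510.20456, 2025.

\bibitem[J\'aJ92]{Jaj92}
J.~J\'aJ\'a.
\emph{An Introduction to Parallel Algorithms}.
Addison-Wesley, 1992.

\bibitem[Per68]{Per68}
H.~Perfect.
Applications of Menger's graph theorem.
\emph{Journal of Mathematical Analysis and Applications}, 22(1), 1968.

\bibitem[Rei85]{Rei85}
J.~H. Reif.
Depth-first search is inherently sequential.
\emph{Information Processing Letters}, 20(5), 1985.

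\bibitem[Smi86]{Smi86}
J.~R. Smith.
Parallel algorithms for depth-first searches I: Planar graphs.
\emph{SIAM Journal on Computing}, 15(3), 1986.

\bibitem[Tar72]{Tar72}
R.~E. Tarjan.
Depth-first search and linear graph algorithms.
\emph{SIAM Journal on Computing}, 1(2), 1972.

\end{thebibliography}
\end{document}
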